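# Localization for higher Chow groups of arbitrary Noetherian schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the localization theorem for Bloch's cycle complexes, cubical and simplicial, on every Noetherian scheme. No base field, Dedekind base or sheafification is needed. The same argument proves localization for the homotopy niveau tower of $G$-theory and of any motivic spectrum. We deduce Nisnevich descent, homotopy invariance, the comparison of the cubical and simplicial complexes, and the spectral sequence from higher Chow groups to $G$-theory.

## 1. Introduction

### 1.1. Known results

Let $Z\subset X$ be a closed subscheme with open complement $U$. The localization theorem says that the cycle complexes of $Z$, $X$ and $U$ form a distinguished triangle.

Bloch [B2] proved it for quasi-projective schemes over a field. Levine [L2, Theorem 1.7] proved it for schemes of finite type over a regular base $S$ of dimension at most one, after sheafifying on $S$. For the complexes themselves, his theorem requires $S$ to be semi-local. Levine also treated the homotopy niveau tower in [L2] and [L3]. Park [P] gave a purely cubical argument for schemes of finite type over a field.

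Thus even over $\mathbb Z$ only a sheafified statement has been available, and the groups are defined by Zariski hypercohomology; see Geisser [G] and the recent work of Taylor [Ta]. The cubical and simplicial complexes were compared over a field by Levine [L1]. Xu [X] extended the comparison to smooth schemes over certain semi-local principal ideal domains and, after sheafification, over Dedekind domains. Déglise, Feld and Jin [DFJ, §1.3] record localization over a general base as an open problem.

### 1.2. New results

A *grading* of a Noetherian scheme $X$ is a function $\delta:X\to\mathbb Z$ such that $\delta(x')<\delta(x)$ whenever $x'\ne x$ is a specialization of $x$ (compare [Th]). Every dimension function is a grading. So is $x\mapsto-\dim\mathcal O_{X,x}$, so **every Noetherian scheme has a grading**. We grade a scheme $Y$ of finite type over $X$ by
$$\delta(y)=\delta(x)+\operatorname{trdeg}(y/x),$$
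where $x$ is the image of $y$ and $\operatorname{trdeg}(y/x)$ is the transcendence degree of $\kappa(y)/\kappa(x)$. For a subset $W$, put $\delta(W)=\sup_{w\in W}\delta(w)$.

All products are over $\mathbb Z$. Let $\square^n=\mathbb A^n$, with faces given by equations $y_i=0$ or $y_i=1$. The map $y\mapsto y/(y-1)$ identifies this with the cube of [P]. Let $\Delta^n=\{s_0+\dots+s_n=1\}$, with faces given by equations $s_i=0$. A *cell* is a cube or a simplex. A cell counts as a face of itself, and $|F|$ denotes the dimension over $\mathbb Z$ of a face $F$.

Fix $d\in\mathbb Z$. For a cell $P$, a closed subset $W\subset X\times P$ is *admissible* if
$$\delta\bigl(W\cap(X\times F)\bigr)\le d+|F|\quad\text{for every face }F.$$
Let $z_d(X,P)$ be the free abelian group on the admissible integral closed subschemes $W$ with $\delta(W)=d+|P|$. A face map takes the part of dimension $d+|P|-1$ of the cycle of the scheme-theoretic intersection with a facet. We obtain the simplicial complex $z_d^\Delta(X)$ and, after dividing by degenerate cycles, the cubical complex $z^\square_d(X)$. Section 3 verifies that these are complexes in this generality.

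Over a field or a Dedekind base, with the usual dimension function, these are the usual complexes. For $\delta(x)=-\dim\mathcal O_{X,x}$, the complex $z_{-q}^\Delta(X)$ is Bloch's complex $z^q(X,\bullet)$ defined by codimension.

**Theorem A.** *Let $X$ be any Noetherian scheme, with any grading. Let $i:Z\to X$ be a closed immersion with open complement $j:U\to X$. For $\star\in\{\square,\Delta\}$ and $d\in\mathbb Z$, the sequence*
$$0\to z_d^\star(Z)\xrightarrow{i_*}z_d^\star(X)\xrightarrow{j^*}z_d^\star(U)$$
*is exact, and the cokernel of $j^*$ is acyclic.*

Next let $E$ be either $G$-theory or the presheaf of spectra on smooth $X$-schemes represented by an object of $\mathrm{SH}(X)$. Put $E^W(Y)=\operatorname{fib}(E(Y)\to E(Y\setminus W))$ and
$$E_{(d)}(X)=\Bigl|\,n\mapsto\operatorname*{colim}_{W\text{ admissible}}E^W(X\times\Delta^n)\Bigr|.$$
Define $E^Z_{(d)}(X)$ by allowing only $W\subset Z\times\Delta^n$. For $G$-theory this is $G_{(d)}(Z)$, by dévissage.

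**Theorem B.** *In the situation of Theorem A, $E^Z_{(d)}(X)\to E_{(d)}(X)\to E_{(d)}(U)$ is a fibre sequence.*

Write $\mathrm{CH}_d(X,n)=H_n(z_d^\Delta(X))$, and write $\mathrm{CH}^q=\mathrm{CH}_{-q}$ when $\delta(x)=-\dim\mathcal O_{X,x}$.

**Corollary C.** *Let $X$ be a graded Noetherian scheme.*

1. *Both cycle complexes send elementary Nisnevich squares to homotopy cartesian squares. If $\dim X<\infty$, their homology agrees with their Zariski and Nisnevich hypercohomology.*
2. *Pull-back $z_d^\star(X)\to z^\star_{d+1}(X\times\mathbb A^1)$ is a quasi-isomorphism.*
3. *There is a natural quasi-isomorphism $z_d^\Delta(X)\to z_d^\square(X)$.*
4. *If $\delta$ is bounded below, there is a strongly convergent spectral sequence*
$$E^1_{p,q}=\mathrm{CH}_p(X,p+q)\Longrightarrow G_{p+q}(X).$$
5. *If $X$ is regular, separated and of finite dimension, then $K_n(X)_{\mathbb Q}\cong\bigoplus_q\mathrm{CH}^q(X,n)_{\mathbb Q}$.*

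For example, by (1) the motivic cohomology of a smooth $\mathbb Z$-scheme is computed by global cycles: $H^{2q-n}(X,\mathbb Z(q))=H_n(z^q(X,\bullet))$.

### 1.3. Method

The idea of subdividing a cube about a general point by monomial maps is due to Bloch [B2] and was developed by Levine [L2]. From Park [P] we take the use of normalized cycles, and the homotopy in Step 3 of Section 6 is a version of his bi-division homotopy.

Over a general base the required point need not exist: $\mathbb A^1\setminus\{0,1\}$ has no $\mathbb Z$-point. We keep the point as a parameter throughout. At the end we remove it using finite flat multisections defined over $\mathbb Z$. These need only avoid finitely many generic points, rather than a closed subset of every fibre, so no semi-local hypothesis arises.

We replace towers of blow-ups and Hironaka's polyhedral game by a Gröbner degeneration over a Noetherian ring, in the spirit of the Gröbner fan [MR] and of tropical compactifications [Te]. All subdivisions, and the homotopies between them, then come from one chain complex of lattice vectors. The proofs of Theorems A and B use no earlier moving lemma.

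## 2. Permissible maps

We first check that $\delta$ is a grading on a scheme $Y$ of finite type over $X$. Let $y'\neq y$ be a specialization of $y$, and let $x',x$ be their images. The dimension inequality [Ma, Theorem 15.5] gives
$$1+\operatorname{trdeg}(y'/x')\le\dim\mathcal O_{\overline{\{x\}},x'}+\operatorname{trdeg}(y/x).$$
Since $\dim\mathcal O_{\overline{\{x\}},x'}\le\delta(x)-\delta(x')$, we get $\delta(y')<\delta(y)$.

In particular, a locally closed subset and its closure have the same $\delta$. If a function $f$ vanishes at no generic point of a closed set $W$, then
$$\delta(W\cap\{f=0\})\le\delta(W)-1.\tag{2.1}$$

A *space* is a scheme $V$ isomorphic to a nonempty open subscheme of some $\mathbb A^N_{\mathbb Z}$. We write $|V|=N$. An important example is
$$T=\operatorname{Spec}\mathbb Z[c,c^{-1},(1-c)^{-1}].$$

Let $B$ be a space and $P$ a cell. For a point $z$ of a scheme over $B\times P$, let $F(z)$ be the smallest face of $P$ containing its image, and put
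$$\rho(z)=|B|+|F(z)|.$$
A closed subset $W$ of $X\times B\times P$ or of $U\times B\times P$ is *admissible* if $\delta(w)\le d+\rho(w)$ for all $w\in W$. For $B=\operatorname{Spec}\mathbb Z$ this is the earlier definition. A closed subset of $U\times B\times P$ is *extendable* if its closure in $X\times B\times P$ is admissible. Both classes are stable under finite unions and passage to closed subsets.

Let $B'$ be another space and $Q$ another cell. A morphism $\varphi:B'\times Q\to B\times P$ is *permissible* if
$$\operatorname{trdeg}(z/\varphi z)\le\rho(z)-\rho(\varphi z)\quad\text{for all }z\in B'\times Q.\tag{2.2}$$
We use the same letter for its base change to $X$ or $U$.

Transcendence degree is additive in towers and does not increase under base change. Hence permissible maps are stable under composition and under product with the identity of a space. For the same reason, their inverse images preserve admissible sets, and therefore extendable sets. A permissible map that factors through a face is permissible as a map to that face.

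Let $\iota_i^\epsilon:\square^{n-1}\to\square^n$ insert $\epsilon\in\{0,1\}$ in position $i$. Let $p_i:\square^n\to\square^{n-1}$ forget $y_i$. Let $\mu_j:\square^{n+1}\to\square^n$ replace $(y_j,y_{j+1})$ by $y_jy_{j+1}$. Define $\pi_n:\square^n\to\Delta^n$ by
$$s_k=y_1\cdots y_k(1-y_{k+1})\quad(0\le k<n),\qquad s_n=y_1\cdots y_n.$$

**Lemma 2.1.**

(a) *Face inclusions, simplicial degeneracies and the maps $p_i,\mu_j,\pi_n$ are permissible. So are projections and open immersions in the factor $B$.*

(b) *Suppose $\varphi:T^n\times\square^m\to\square^n$ has coordinates $a_ic_i+b_i$, where $a_i,b_i$ are functions on $\square^m$. Then (2.2) holds at $z$ if, for each $i$, either $a_i(z)\ne0$ or $b_i(z)\in\{0,1\}$.*

*Proof.* (a) The claims for face inclusions, projections and open immersions are immediate.

Consider $\mu_j$. If $y_j$ or $y_{j+1}$ equals $0$ or $1$ at $z$, then on the corresponding facet $\mu_j$ is a composite of projections and face inclusions. Otherwise the transcendence degree is at most $1$, and $\rho$ drops by at least $1$. The same argument applies to a degeneracy $(s_i,s_{i+1})\mapsto s_i+s_{i+1}$.

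For $\pi_n$, let $k$ be the first index with $y_k(z)=0$, or $k=n+1$ if there is none. The $y_i(z)$ with $i<k$ are determined by $\pi_nz$, and $\rho(\pi_nz)=\#\{i<k:y_i(z)\neq1\}$. The transcendence degree is therefore at most $\#\{i>k:y_i(z)\ne0,1\}=\rho(z)-\rho(\pi_nz)$.

(b) Let $k$ be the number of $i$ with $a_i(z)\ne0$. Then $\rho(\varphi z)\le k$. The field $\kappa(z)$ is generated over $\kappa(\varphi z)$ by the cube coordinates and the other $n-k$ parameters $c_i$. Its transcendence degree is at most $|F(z)|+n-k=\rho(z)-k$. ∎

## 3. Support theories

### 3.1. The general statement

A *triple* $(V,W,W_0)$ consists of a space $V$ and closed subsets $W_0\subset W\subset U\times V$ with $\delta(W)\le d+|V|$. A morphism $(V',W',W'_0)\to(V,W,W_0)$ is a morphism $g:V'\to V$ with $g^{-1}W\subset W'$ and $g^{-1}W_0\subset W_0'$.

Call $f\in\mathbb Z[c]$ *suitable* if it is monic of positive degree and $f(0)=f(1)=1$. Then $D_f=\operatorname{Spec}\mathbb Z[c]/(f)$ is a closed subscheme of $T$, finite and free over $\mathbb Z$. For a closed set $W\subset U\times T\times V$, let $W_f\subset U\times V$ be the image of $W\cap\{f=0\}$. It is closed, and $\delta(W_f)=\delta(W\cap\{f=0\})$. We use the same notation over $X$.

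**Definition.** A *support theory* is a contravariant functor $h$ from triples to abelian groups with the following properties.

- **(S1)** $h(V,W,W)=0$.
- **(S2)** For each suitable $f$ and each triple $(T\times V,W,W_0)$ with $\delta(W_f)\le d+|V|$, there is a homomorphism
$$\operatorname{tr}_f:h(T\times V,W,W_0)\to h(V,W_f,(W_0)_f).$$
It is natural for morphisms of the form $\mathrm{id}_T\times g$ between such triples.
- **(S3)** Let $\mathrm{pr}:(T\times V,T\times W,T\times W_0)\to(V,W,W_0)$ be the projection. If $f,f'$ are suitable of degrees $2N+1$ and $2N$, then $(\operatorname{tr}_f-\operatorname{tr}_{f'})\mathrm{pr}^*=\mathrm{id}$.

Given $h$, define the filtered colimit
$$A(B;P)=\operatorname*{colim}_{\substack{W\text{ admissible}\\W_0\subset W\text{ extendable}}}h(B\times P,W,W_0).$$
It is contravariant for permissible maps. We omit $B$ when $B=\operatorname{Spec}\mathbb Z$.

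The groups $A(B;\Delta^\bullet)$ form a complex $A^\Delta(B)$ in the usual way. The groups $A(B;\square^\bullet)$ form a complex with differential
$$\partial=\sum_i(-1)^{i-1}(\partial_i^1-\partial_i^0),\qquad\partial_i^\epsilon=(\iota_i^\epsilon)^*.$$
Put $q_n=\prod_{i=1}^n(1-\iota_i^0p_i)$, a formal sum of maps $\square^n\to\square^n$. The idempotents $\iota_i^0p_i$ commute. Hence $q_n^*$ is a projector whose kernel is the subcomplex of degenerate elements and whose image is the subcomplex
$$A^\square(B)_n=\bigcap_i\ker\partial_i^0.$$
So $A^\square(B)$ is a natural direct summand of $A(B;\square^\bullet)$. We identify it with the quotient by degenerate elements.

**Theorem 3.1.** *For every support theory, $A^\square$ and $A^\Delta$ are acyclic.*

This is proved in Sections 4–7.

### 3.2. Cycles form a support theory

Let $W\subset U\times V$ be closed with $\delta(W)\le d+|V|$. Let $\mathcal Z(W)$ be the free abelian group on the points $w\in W$ with $\delta(w)=d+|V|$. These are generic points of $W$. An object $M\in D^b_{\rm coh}(U\times V)$ supported in $W$ has a cycle
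$$[M]=\sum_w\sum_k(-1)^k\operatorname{length}(H^k(M)_w)\cdot w\in\mathcal Z(W).$$
By dévissage, $\mathcal Z(W)$ is the Grothendieck group of such objects modulo the classes of the *small* sheaves, meaning those with $\delta(\operatorname{supp}M)<d+|V|$.

We use the following case of Serre's theorem on Koszul complexes [Se, Chapter IV, A.3]. Let $M$ be a finite module over a Noetherian local ring, and let $f_1,\dots,f_N$ lie in the maximal ideal. If $M/(f_1,\dots,f_N)M$ has finite length and $\dim M<N$, then the Koszul complex of $f_1,\dots,f_N$ on $M$ has Euler characteristic zero.

**Lemma 3.2.** *For a morphism of triples $g$, the formula $g^*[M]=[Lg^*M]$ gives a well-defined map $\mathcal Z(W)\to\mathcal Z(W')$. With these maps, $h(V,W,W_0)=\mathcal Z(W)/\mathcal Z(W_0)$ is a support theory.*

*Proof.* Let $x_1,\dots,x_N$ be coordinates on $V$. The graph of $g$ in $U\times V'\times V$ is cut out by the regular sequence $x_i-g^*x_i$. For a coherent sheaf $M$, the complex $Lg^*M$ is thus computed by the Koszul complex of this sequence on the flat pull-back $\widetilde M$ of $M$. In particular it is bounded.

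Suppose $M$ is small. Let $w'\in W'$ have $\delta(w')=d+|V'|$, and regard it as a point of the graph. The Koszul homology at $w'$ has finite length, since $w'$ is a generic point of $W'$. Moreover
$$\dim\widetilde M_{w'}\le(d+N-1+|V'|)-\delta(w')=N-1.$$
Serre's theorem gives $[Lg^*M]=0$. So $g^*$ is well defined. It is functorial because $Lg^*$ is, and it carries $\mathcal Z(W_0)$ into $\mathcal Z(W_0')$.

Property (S1) is clear. Let $e:U\times D_f\times V\to U\times T\times V$ be the inclusion and $\nu:U\times D_f\times V\to U\times V$ the finite free projection. Set
$$\operatorname{tr}_f[M]=[\nu_*Le^*M].$$
If $M$ is small, the same argument with the single equation $f$ shows that $Le^*M$ has zero cycle in dimension $d+|V|$. The same then holds for $\nu_*Le^*M$, because $\nu$ preserves $\delta$ and multiplies lengths by residue degrees. So $\operatorname{tr}_f$ is well defined.

Base change for the finite flat map $\nu$ gives (S2). The isomorphism $\nu_*Le^*\mathrm{pr}^*M\cong M^{\oplus\deg f}$ gives (S3). ∎

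For flat $g$ this is the usual flat pull-back. An integral subscheme generating $z_d(U,P)$ lies in no facet, so for facet inclusions we recover the face maps of Section 1.2. The construction applies to any graded Noetherian scheme in place of $U$. This justifies the definition of the complexes $z_d^\star$.

**Theorem 3.1 implies Theorem A.** The kernel of $z_d(X,P)\to z_d(U,P)$ is $z_d(Z,P)$. Its image consists of the cycles with extendable support. For the support theory of Lemma 3.2 we therefore have exact sequences
$$0\to z_d(Z,P)\to z_d(X,P)\to z_d(U,P)\to A(P)\to0.$$
In the cubical case they remain exact after applying the projector $q^*$. So the cokernels in Theorem A are $A^\square$ and $A^\Delta$. ∎

## 4. Removing parameters

From here through Section 7, $h$ is an arbitrary support theory.

**Proposition 4.1.** *Let $P^\bullet$ be $\square^\bullet$ or $\Delta^\bullet$, and let $B$ be $T^r$ or $\mathbb A^r$. Then $\mathrm{pr}^*:A(P^\bullet)\to A(B;P^\bullet)$ is injective on homology.*

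*Proof.* The case of $\mathbb A^r$ follows by restricting to $T^r$. By induction it suffices to show, for any space $B$, that $A(B;P^\bullet)\to A(T\times B;P^\bullet)$ is injective on homology.

Suppose $\mathrm{pr}^*\xi=\partial\eta$, with $\xi$ of degree $n$. Choose representatives
$$\xi\in h(B\times P^n,W,W_0),\qquad\eta\in h(T\times B\times P^{n+1},W',W_0').$$
The colimits are filtered, so both sides of the equation are defined and equal in some $h(T\times B\times P^n,W'',W_0'')$, with $W''$ admissible and $W_0''$ extendable.

Consider the four admissible sets $W'$, $W''$, $\overline{W_0'}$ and $\overline{W_0''}$, where closures are taken over $X$. Intersect each with every face. Let $\Omega\subset T$ be the finite set of images of the generic points of all these intersections.

Specialize each point of $\Omega$ to a closed point of $\mathbb A^1_{\mathbb Z}$. Choose a monic $g\in\mathbb Z[c]$ vanishing at these closed points, for instance a product of monic lifts of their minimal polynomials. For $k\ge1$, the polynomial
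$$f=1+c^k(c-1)g$$
is suitable. It equals $1$ at the chosen closed points, so it vanishes at no point of $\Omega$.

By (2.1), applying $(-)_f$ to any of our four sets gives an admissible set. Hence $W'_f$ and $W''_f$ are admissible, while $(W_0')_f$ and $(W_0'')_f$ are extendable. By (S2),
$$\operatorname{tr}_f\mathrm{pr}^*\xi=\partial\operatorname{tr}_f\eta\quad\text{in }A(B;P^n).$$
Two consecutive values of $k$ give such polynomials $f,f'$ of degrees $2N+1$ and $2N$. By (S3), $\xi=\partial(\operatorname{tr}_f\eta-\operatorname{tr}_{f'}\eta)$. ∎

## 5. Monomial cubes

### 5.1. Gröbner degenerations over a Noetherian ring

Let $R$ be a Noetherian ring and $R[u]=R[u_1,\dots,u_n]$. Let $g=\sum r_\alpha u^\alpha$ be nonzero; its *exponents* are the $\alpha$ with $r_\alpha\neq0$. For $w\in\mathbb N^n$, where $0\in\mathbb N$, let $\deg_wg$ be the maximum of the weights $\langle w,\alpha\rangle$ over the exponents. Let $\operatorname{in}_wg$ be the sum of the terms of this maximal weight.

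**Lemma 5.1.** *Every ideal $\mathfrak a\subset R[u]$ contains a finite set $\mathcal G$ of nonzero elements with the following property. For all $w\in\mathbb N^n$ and all nonzero $g\in\mathfrak a$, the form $\operatorname{in}_wg$ lies in the ideal generated by $\operatorname{in}_w\mathcal G$.*

*Proof.* We adapt the compactness argument of [Si]. A monomial order is a translation-invariant total order on $\mathbb N^n$ with least element $0$. It is a well-ordering. Leading terms include their coefficients.

Call a finite set $\mathcal G\subset\mathfrak a\setminus\{0\}$ a *basis* for the order $<$ if the ideal $L$ generated by its leading terms contains the leading term of every nonzero element of $\mathfrak a$. A basis exists because $R[u]$ is Noetherian. Any term $ru^\alpha\in L$ is the $u^\alpha$-term of a combination
$$\sum_ir_iu^{\beta_i}g_i,\qquad r_i\in R,\ g_i\in\mathcal G,\tag{5.1}$$
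in which each $u^{\beta_i}g_i$ has leading monomial $u^\alpha$.

We claim that $\mathcal G$ is also a basis for every order $<'$ that selects the same leading terms on $\mathcal G$. If not, take $g\in\mathfrak a$ whose $<'$-leading term is not in $L$. Repeatedly remove the $<'$-largest term of $g$ lying in $L$ by subtracting a combination (5.1). The process terminates and does not change the $<'$-leading term. The result is a nonzero element of $\mathfrak a$ with no term in $L$. This is impossible, since its $<$-leading term must lie in $L$.

The monomial orders form a closed, hence compact, subset of $\{0,1\}^{\mathbb N^n\times\mathbb N^n}$. By the claim, a basis for one order is a basis for all orders in a neighbourhood. A finite union of bases is therefore a basis $\mathcal G$ for all orders.

Given $w$, choose a monomial order refining the $w$-weight, and induct on the leading monomial of $g$. Subtract a combination (5.1) cancelling the leading term of $g$, and call the result $g'$. Then $\operatorname{in}_wg-\sum r_iu^{\beta_i}\operatorname{in}_wg_i$ is either $0$ or $\operatorname{in}_wg'$. This completes the induction. ∎

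Let $\Lambda$ be a finite set of integral linear forms on $\mathbb Z^n$. A sequence $v=(v_1,\dots,v_m)$ in $\mathbb Z^n$ is *$\Lambda$-small* if, for each $\lambda\in\Lambda$, the numbers $\lambda(v_j)$ are all $\ge0$ or all $\le0$. Write $ct^v$ for the point with coordinates $c_i\prod_jt_j^{v_{ji}}$.

**Lemma 5.2.** *Let $S=\operatorname{Spec}R$ be graded, and let $Y\subset S\times\mathbb G_m^n$ be closed with $\delta(Y)\le e$. For a sequence $v=(v_1,\dots,v_m)$ in $\mathbb N^n$, let $Y_v$ be the closure in $S\times\mathbb G_m^n\times\square^m$ of*
$$Y_v^\circ=\{(x,c,t):\text{all }t_j\ne0,\ (x,ct^v)\in Y\}.$$
*There is a finite set $\Lambda$ such that, for every $\Lambda$-small $v$ of any length,*
$$\delta(z)\le e+|F(z)|\quad\text{for all }z\in Y_v.$$

*Proof.* Use the inverse coordinates $u_i=c_i^{-1}$ on $\mathbb G_m^n$. Let $\mathfrak a\subset R[u]$ be the ideal of polynomials vanishing at all points of $Y$, and choose $\mathcal G$ as in Lemma 5.1. For $w\in\mathbb N^n$, let $Y^w\subset S\times\mathbb G_m^n$ be the zero set of $\operatorname{in}_w\mathcal G$.

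*Step 1: $\delta(Y^w)\le e$.* Consider the one-term sequence $(w)$. We have $Y^\circ_{(w)}\cong Y\times\mathbb G_m$ over $S$, so $\delta(Y_{(w)})\le e+1$. By (2.1), $\delta(Y_{(w)}\cap\{t=0\})\le e$. It therefore suffices to prove $Y^w\times\{0\}\subset Y_{(w)}$.

Let $\gamma(u,t)\in R[u,t]$ vanish on $Y^\circ_{(w)}$. Such polynomials cut out $Y_{(w)}$. Write
$$\gamma(ut^w,t)=\sum_k\gamma_k(u)t^k.$$
This vanishes on $Y\times\mathbb G_m$, so every $\gamma_k$ lies in $\mathfrak a$. All terms of $\gamma_k$ have weight at most $k$, and its part of weight $k$ is the part of weight $k$ of $\gamma(u,0)$. So each nonzero homogeneous part of $\gamma(u,0)$ has the form $\operatorname{in}_w\gamma_k$. By Lemma 5.1, $\gamma(u,0)$ vanishes on $Y^w$, as required.

*Step 2.* Let $\Lambda$ consist of the forms $\langle-,\alpha-\beta\rangle$, where $\alpha,\beta$ are exponents of the same element of $\mathcal G$. Let $v$ be $\Lambda$-small and let $z\in Y_v$. Put
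$$J_0=\{j:t_j(z)=0\},\qquad w=\sum_{j\in J_0}v_j.$$
For $g=\sum r_\alpha u^\alpha\in\mathcal G$, the polynomial
$$\sum_\alpha r_\alpha u^\alpha\prod_jt_j^{\,\deg_{v_j}g-\langle v_j,\alpha\rangle}$$
vanishes on $Y_v^\circ$, hence at $z$. When we set $t_j=0$ for $j\in J_0$, the surviving exponents are those that maximize $\langle v_j,-\rangle$ for every $j\in J_0$.

These are exactly the exponents that maximize $\langle w,-\rangle$. One direction is clear. For the other, let $\alpha$ maximize $\langle w,-\rangle$ and let $\beta$ be any exponent. The numbers $\langle v_j,\alpha-\beta\rangle$, for $j\in J_0$, have a common weak sign and a nonnegative sum. So they are all nonnegative.

It follows that the $S$-morphism
$$(x,c,t)\mapsto\Bigl(x,\ c\prod_{j\notin J_0}t_j^{v_j}\Bigr),$$
defined near $z$, sends $z$ to a point $z'\in Y^w$. The field $\kappa(z)$ is generated over $\kappa(z')$ by the $t_j$, and only $|F(z)|$ of these differ from $0$ and $1$. Hence $\delta(z)\le\delta(z')+|F(z)|\le e+|F(z)|$. ∎

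### 5.2. Small monomial cubes make supports extendable

Let $v=(v_1,\dots,v_m)$ be a sequence of nonzero vectors of $\mathbb Z^n$ lying in a common closed orthant. Define $\varphi_v:T^n\times\square^m\to\square^n$ by
$$\varphi_v(c,t)_i=\begin{cases}c_i\prod_jt_j^{v_{ji}}&\text{if }v_{ji}\ge0\text{ for all }j,\\[2pt]1-(1-c_i)\prod_jt_j^{-v_{ji}}&\text{if }v_{ji}\le0\text{ for all }j.\end{cases}$$
When both formulas apply, both give $c_i$. The map $\varphi_v$ is permissible by Lemma 2.1(b).

**Proposition 5.3.** *Let $W\subset U\times\square^n$ be admissible. There is a finite set $\Lambda$ such that $\varphi_v^{-1}W$ is extendable for every $\Lambda$-small sequence $v$ as above.*

*Proof.* We may take finite unions of sets $\Lambda$. So we may treat each member of a finite affine cover of $X$, and each orthant, separately. Assume that $X$ is affine. By the symmetries $y_i\mapsto1-y_i$, $c_i\mapsto1-c_i$, assume also that all $v_j$ lie in $\mathbb N^n$.

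For $I\subset\{1,\dots,n\}$, identify $\mathbb G_m^I$ with the locus in $\square^n$ where exactly the coordinates in $I$ are nonzero. Let $W_I$ be the closure of $W\cap(U\times\mathbb G_m^I)$ in $X\times\mathbb G_m^I$. Admissibility gives $\delta(W_I)\le d+|I|$. Apply Lemma 5.2 to each $W_I$ with $e=d+|I|$, and let $\Lambda$ consist of all the resulting forms, pulled back to $\mathbb Z^n$.

Let $v$ be $\Lambda$-small. Partition $\varphi_v^{-1}W$ according to the set $J=\{j:t_j\ne0\}$. A point $z$ of its closure over $X$ lies in the closure of one piece. Fix the corresponding $J$, and put
$$I=\{i:v_{ji}=0\text{ for all }j\notin J\},\qquad v'=(v_j|_I)_{j\in J}.$$
This piece lies over the face $\square^J=\{t_j=0\text{ for }j\notin J\}$, and $\varphi_v$ maps it into $U\times\mathbb G_m^I$. The projection
$$X\times T^n\times\square^J\to X\times\mathbb G_m^I\times\square^J$$
therefore maps the piece, and so also its closure, into $(W_I)_{v'}$. This projection has relative dimension $n-|I|$. Lemma 5.2 gives
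$$\delta(z)\le(n-|I|)+(d+|I|)+|F(z)|=d+\rho(z).\qquad∎$$

### 5.3. A complex of lattice vectors

Fix $n\ge1$. Let $\mathcal K_m$ be the free abelian group on the sequences of $m$ nonzero vectors of $\mathbb Z^n$ lying in a common closed orthant. The empty sequence generates $\mathcal K_0$. Set
$$\partial(v_1,\dots,v_m)=\sum_j(-1)^{j-1}(v_1,\dots,\widehat{v_j},\dots,v_m).$$
With $e_1,\dots,e_n$ the standard basis, put
$$o=\sum_{\varepsilon\in\{\pm1\}^n}\varepsilon_1\cdots\varepsilon_n\,(\varepsilon_1e_1,\dots,\varepsilon_ne_n)\in\mathcal K_n.$$
This is a cycle, because deleting the $i$th entry gives a sequence independent of $\varepsilon_i$.

**Lemma 5.4.** *For every finite $\Lambda$, the cycle $o$ is homologous in $\mathcal K$ to a combination of $\Lambda$-small sequences.*

*Proof.* Let $\Sigma_0$ be the fan of orthants. Cut it by the hyperplanes $\lambda=0$, for nonzero $\lambda\in\Lambda$, and take a rational barycentric subdivision $\Sigma$. These two simplicial fans define triangulations of a sphere, the second subdividing the first.

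Order the rays of each fan. Represent each cone by the increasing sequence of the primitive vectors of its rays. This embeds the augmented simplicial chain complexes, shifted by one, as subcomplexes $C(\Sigma_0)$ and $C(\Sigma)$ of $\mathcal K$. All generators of $C(\Sigma)$ are $\Lambda$-small. If we let $\pm e_i$ precede $\pm e_{i+1}$, then $o\in C(\Sigma_0)$.

For a nonzero cone $\tau\in\Sigma_0$, let $\mathcal K(\tau)$ be spanned by the sequences in $\tau$, including the empty one. This complex is exact: inserting a fixed nonzero vector of $\tau$ at the front is a contraction.

The inclusion and the classical subdivision operator $\operatorname{sd}:C(\Sigma_0)\to C(\Sigma)$ give two chain maps $C(\Sigma_0)\to\mathcal K$. They agree in degree $0$, and both carry the generator of $\tau$ into $\mathcal K(\tau)$. By the acyclic carrier lemma they are homotopic. So $o$ is homologous to $\operatorname{sd}(o)$. ∎

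## 6. Proof of Theorem 3.1 for cubes

Every admissible subset of $U\times\square^0$ is extendable. Hence $A(\square^0)=0$ by (S1). Let $n\ge1$, and let $\xi\in A^\square_n$ satisfy $\partial\xi=0$.

**Step 1: we may assume that all faces of $\xi$ vanish.** This is the usual normalization argument. The maps $\mu_j^*$ preserve the subgroups $\bigcap_i\ker\partial_i^0$, and
$$\partial_i^1\mu_j^*=\begin{cases}\mu_{j-1}^*\partial_i^1&i<j,\\\mathrm{id}&i=j,\ j+1,\\\mu_j^*\partial_{i-1}^1&i>j+1.\end{cases}$$
Suppose $1\le j<n$ and $\partial_i^1\xi=0$ for $i<j$. These identities and $\partial\xi=0$ give
$$\partial\mu_j^*\xi=(-1)^{j-1}\mu_j^*\partial_j^1\xi.$$
So $\xi-\mu_j^*\partial_j^1\xi$ is homologous to $\xi$, and it is killed by $\partial_i^1$ for all $i\le j$. By induction we may assume $\partial_i^1\xi=0$ for $i<n$. Then $\partial\xi=0$ gives $\partial_n^1\xi=0$.

**Step 2: the subdivision of $\xi$ is a boundary.** Define
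$$\Phi:\mathcal K_m\to A(T^n;\square^m),\qquad\Phi(v)=\varphi_v^*\xi.$$
Setting $t_j=1$ in $\varphi_v$ deletes $v_j$ from the sequence. Setting $t_j=0$ gives a map into a facet of $\square^n$, because $v_j\ne0$. The pull-back of $\xi$ along this last map is zero by Step 1. Hence $\Phi$ is a chain map.

Represent $\xi$ in $h(\square^n,W,W_0)$, and choose $\Lambda$ for $W$ by Proposition 5.3. Let $v$ be $\Lambda$-small. Then $\varphi_v^{-1}W$ is extendable, so $\Phi(v)$ lies in the image of
$$h(T^n\times\square^m,\varphi_v^{-1}W,\varphi_v^{-1}W)=0.$$
Thus $\Phi$ kills all $\Lambda$-small sequences. By Lemma 5.4, $\Phi(o)$ is a boundary.

**Step 3: $\Phi(o)$ is homologous to $\mathrm{pr}^*\xi$.** Give $\square^{n+1}$ the coordinates $(s,t_1,\dots,t_n)$. For $\varepsilon\in\{\pm1\}^n$, define $H_\varepsilon:T^n\times\square^{n+1}\to\square^n$ by
$$H_\varepsilon(c,s,t)_i=\begin{cases}(1-s+sc_i)\,t_i&\varepsilon_i=1,\\1-s(1-c_i)\,t_i&\varepsilon_i=-1.\end{cases}$$
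Where $s\ne0$, condition (2.2) holds by Lemma 2.1(b). On the facet $s=0$, the map is a composite of projections and face inclusions. So $H_\varepsilon$ is permissible.

We compute the faces of $\eta=\sum_\varepsilon\varepsilon_1\cdots\varepsilon_nH_\varepsilon^*\xi$.

- The face $s=1$ is $\Phi(o)$.
- On $s=0$, the map $H_{(1,\dots,1)}$ is the projection, and every other $H_\varepsilon$ lands in a facet. So this face is $\mathrm{pr}^*\xi$.
- On $t_i=0$, every $H_\varepsilon$ lands in a facet. So this face is zero.
- On $t_i=1$, the map $H_\varepsilon$ does not depend on $\varepsilon_i$. So the terms cancel in pairs.

Therefore $\partial\eta=\Phi(o)-\mathrm{pr}^*\xi$.

By Steps 2 and 3, $\mathrm{pr}^*\xi$ is a boundary in $A(T^n;\square^\bullet)$. By Proposition 4.1, $\xi$ is a boundary in $A(\square^\bullet)$, and hence in its direct summand $A^\square$. This proves that $A^\square$ is acyclic. ∎

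## 7. Proof of Theorem 3.1 for simplices

For a cell $P$, let $S^\Delta_m(P)$ be the free abelian group on the permissible maps $\mathbb A^r\times\Delta^m\to P$. Here we take the colimit over $r$ along the projections $\mathbb A^{r+1}\to\mathbb A^r$. Define $S_m^\square(P)$ in the same way using $\square^m$, and divide by the *degenerate* maps, those independent of some cube coordinate. Restriction to facets makes both into chain complexes, augmented over $\mathbb Z$.

**Lemma 7.1.** *The augmented complexes $S^\Delta(P)$ and $S^\square(P)$ are exact.*

*Proof.* Identify $P$ with $\mathbb A^n$. Take a cycle, and write all its terms $\varphi$ with the same parameters $b\in\mathbb A^r$. Introduce new parameters $a\in\mathbb A^n$.

In the simplicial case, choose $D\ge1$ exceeding the degrees of polynomials defining these terms, and put
$$C\varphi(b,a,s)=s_0a+(1-s_0)^D\,\varphi\Bigl(b,\frac{s_1}{1-s_0},\dots,\frac{s_{m+1}}{1-s_0}\Bigr).$$
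In the cubical case, put
$$C\varphi(b,a,y_0,y)=(1-y_0)a+y_0\varphi(b,y).$$
These are polynomial maps. The coefficient of $a$ vanishes exactly on one facet, and there $C\varphi$ is a projection followed by $\varphi$. At any other point $z$, the value of $a$ is determined by $b$, the cell coordinates and the image of $z$. The transcendence degree in (2.2) is then at most $r+|F(z)|=\rho(z)-n$. So $C\varphi$ is permissible.

The cubical operator $C$ preserves degenerate maps. In both cases $\partial C\varphi=\varphi-C\partial\varphi$ for $m>0$, and $\partial C\varphi=\varphi-a$ for $m=0$. So every cycle of the augmented complex bounds. ∎

**Proposition 7.2.** *The maps $\pi_n^*$ define chain maps $\alpha:A^\Delta(B)\to A^\square(B)$. There is a chain map $\beta:A^\square\to\operatorname{colim}_rA^\Delta(\mathbb A^r)$ such that $\beta\alpha$ and $\alpha\beta$ are both homotopic to $\mathrm{pr}^*$.*

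*Proof.* We use acyclic models. For $P^\bullet=\square^\bullet$ or $\Delta^\bullet$, let $\partial_P$ be the formal signed sum of the facet inclusions $P^{n-1}\to P^n$. For $\star\in\{\square,\Delta\}$, call a sequence $x_n\in S_n^\star(P^n)$ *fundamental* if
$$x_0=\mathrm{id},\qquad\partial x_n=\partial_P\circ x_{n-1}.$$
Since $\partial_P\partial_P=0$, Lemma 7.1 and induction show that fundamental sequences exist. They also show that any two satisfy
$$x_n-x_n'=\partial k_n+\partial_P\circ k_{n-1}$$
for some $k_n\in S_{n+1}^\star(P^n)$. So pull-back along a fundamental sequence is a chain map $A(P^\bullet)\to\operatorname{colim}_rA^\star(\mathbb A^r)$, and any two such maps are homotopic.

The formula for $\pi_n$ shows that $\pi_n\iota_i^1$ is $\pi_{n-1}$ followed by the inclusion of $\{s_{i-1}=0\}$. Likewise $\pi_n\iota_n^0$ is $\pi_{n-1}$ followed by the inclusion of $\{s_n=0\}$. For $i<n$, the map $\pi_n\iota_i^0$ is degenerate. Hence
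$$\pi_n\partial_\square=\partial_\Delta\pi_{n-1}\quad\text{modulo degenerate maps},$$
and $\alpha$ is a chain map. With $A^\square$ viewed as a subcomplex, $\alpha=(\pi_nq_n)^*$. We have $q_n\partial_\square=\partial_\square q_{n-1}$, and precomposition with $q_{n-1}$ kills degenerate maps. Therefore $\pi_nq_n\partial_\square=\partial_\Delta\pi_{n-1}q_{n-1}$.

Choose a fundamental sequence $b_n\in S_n^\Delta(\square^n)$, and let $\beta$ be the restriction of $b^*$ to $A^\square$. Then $\beta\alpha$ is induced by the fundamental sequence $\pi_nq_nb_n\in S^\Delta_n(\Delta^n)$. Similarly $\alpha\beta$ is induced by the fundamental sequence $b_n\pi_n\in S_n^\square(\square^n)$. In each case the identity maps form another fundamental sequence, and it induces $\mathrm{pr}^*$. ∎

Since $A^\square$ is acyclic, $\mathrm{pr}^*\simeq\beta\alpha$ is zero on the homology of $A^\Delta$. By Proposition 4.1 it is also injective. Thus $A^\Delta$ is acyclic. This completes the proofs of Theorem 3.1 and Theorem A. ∎

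**Remark 7.3.** The proofs of Propositions 4.1 and 7.2 apply unchanged if we require $W_0=\emptyset$ in the definition of $A$. For the cycle theory, $A^\star(B)$ then becomes $z^\star_{d+|B|}(U\times B)$.

## 8. Proof of Theorem B

**Lemma 8.1.** *For each $k\in\mathbb Z$, the functor*
$$h_k(V,W,W_0)=\pi_k\operatorname{cofib}\bigl(E^{W_0}(U\times V)\to E^W(U\times V)\bigr)$$
*is a support theory.*

*Proof.* Property (S1) is clear. For $G$-theory, apply $K$-theory to the functor $\nu_*Le^*$ of Lemma 3.2 on coherent complexes with supports. Base change gives (S2), and the natural isomorphism $\nu_*Le^*\mathrm{pr}^*\cong\mathrm{id}^{\oplus\deg f}$ gives (S3).

For a motivic spectrum we use the transfer along a monic polynomial, familiar from the theory of framed correspondences [EHKSY]. Write
$$\langle Y,W\rangle=\Sigma^\infty Y/(Y\setminus W)\in\mathrm{SH}(X),$$
so that $E^W(Y)$ is the spectrum of maps from $\langle Y,W\rangle$ to $E$. Let $\mathbf P=\Sigma^\infty(\mathbb P^1,\infty)\simeq\langle\mathbb A^1,0\rangle$, an invertible object.

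Let $Y=U\times V$, let $W\subset T\times Y$ be closed, and put $W'=W\cap\{f=0\}$. The set $W'$ is closed in $\mathbb P^1\times Y$, misses $\infty\times Y$, and lies over $W_f$. Collapse and Zariski excision give
$$\mathbf P\otimes\langle Y,W_f\rangle\to\langle\mathbb P^1\times Y,W'\rangle\simeq\langle T\times Y,W'\rangle\xrightarrow{(f,\mathrm{id})}\langle\mathbb A^1,0\rangle\otimes\langle T\times Y,W\rangle.$$
This is natural in $V$ and $W$. Cancelling $\mathbf P$, mapping to $E$ and taking cofibres for $W_0\subset W$ defines $\operatorname{tr}_f$ and gives (S2).

By construction, $\operatorname{tr}_f\mathrm{pr}^*$ is multiplication by the class
$$[f]:\mathbf P\to\langle\mathbb P^1,\{f=0\}\rangle\simeq\langle\mathbb A^1,\{f=0\}\rangle\xrightarrow f\langle\mathbb A^1,0\rangle\simeq\mathbf P.$$
This class is defined for every monic polynomial, and $[c]=1$. It depends only on the degree, by the linear homotopy between two monic polynomials of the same degree.

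The zero set of $c^{2N}(c+1)$ is $\{0\}\sqcup\{-1\}$. By excision, its class is the sum of two contributions, each depending only on the function near one component. Near $0$, the homotopy $c^{2N}(1+sc)$ identifies the contribution with $[c^{2N}]$. Near $-1$, the homotopy $(1+s(c^{2N}-1))(c+1)$ identifies it with $[c+1]=1$. In each homotopy the factor involving $s$ equals $1$ along the component, so it is invertible nearby. Hence $[c^{2N+1}]-[c^{2N}]=1$, which gives (S3). ∎

For each admissible $W\subset X\times\Delta^n$, Zariski excision gives a natural fibre sequence
$$E^{W\cap(Z\times\Delta^n)}(X\times\Delta^n)\to E^W(X\times\Delta^n)\to E^{W\cap(U\times\Delta^n)}(U\times\Delta^n).$$
Take the colimit over $W$. The cofibre of $E^Z_{(d)}(X)\to E_{(d)}(X)$ is then the realization of
$$n\mapsto\operatorname*{colim}_{W_0\text{ extendable}}E^{W_0}(U\times\Delta^n).$$
Let $\mathcal C_\bullet$ be the cofibre of the map from this simplicial spectrum to the one defining $E_{(d)}(U)$. We must show $|\mathcal C_\bullet|=0$.

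The complex $\pi_k\mathcal C_\bullet$ is $A^\Delta$ for the support theory $h_k$, so it is acyclic by Theorem 3.1. The spectral sequence of the skeletal filtration,
$$H_p(\pi_k\mathcal C_\bullet)\Longrightarrow\pi_{p+k}|\mathcal C_\bullet|,$$
converges because that filtration is exhaustive and begins in degree $0$. Hence $|\mathcal C_\bullet|=0$. ∎

## 9. Proof of Corollary C

**(1)** Let $X'\to X$ be étale of finite type and an isomorphism over the reduced closed subscheme $Z$. Pull-back maps the localization triangle of $Z\subset X$ to that of $Z\subset X'$, and it is the identity on $z_d^\star(Z)$. This proves the first assertion. The second follows from the Brown–Gersten theorem [BG] and its Nisnevich form [MV, §3.1]: on a Noetherian scheme of finite dimension, the Mayer–Vietoris property implies hyperdescent.

**Reduction to fields.** Let $X$ be reduced, with a generic point $\eta$. Every admissible subset of $\eta\times B\times P$ extends to an admissible subset over a neighbourhood of $\eta$. Indeed, take its closure, and shrink $X$ until every generic point of its intersection with every face lies over $\eta$.

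Consequently $z_d^\star(\eta\times B)$ is the colimit of $z_d^\star(X'\times B)$ over the open neighbourhoods $X'$ of $\eta$. The same holds for $G_{(d)}$, by continuity of $G$-theory [Q, §7].

Now consider a map between such theories that is compatible with the localization sequences and is an equivalence over all residue fields. We claim that it is an equivalence over $X$. By Noetherian induction, assume this for all proper closed subschemes. We may assume $X$ reduced, since the theories do not see nilpotents. By localization, the cofibre of the map is unchanged on restriction to any nonempty open subscheme. Passing to the colimit at a generic point shows that it vanishes.

**(2) and (3).** The simplicial case of (2) reduces in this way to a field, where it is [B1, Theorem 2.1].

For (3), use Remark 7.3 with $U=X$. The map $\alpha=\pi^*$ is injective on homology, because $\beta\alpha\simeq\mathrm{pr}^*$ is. Let $x$ be a cubical homology class. By the simplicial case of (2), $\beta x=\mathrm{pr}^*y$ for some simplicial class $y$ on $X$. Then
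$$\mathrm{pr}^*x=\alpha\beta x=\mathrm{pr}^*\alpha y,$$
and Proposition 4.1 gives $x=\alpha y$. This proves (3), and with it the cubical case of (2).

**(4)** In each simplicial degree, pass to $\pi_0$ and send a coherent complex $M$ to its cycle $[M]$. By Lemma 3.2 this defines the cycle map
$$\mathrm{cl}:G_{(d)}(X)/G_{(d-1)}(X)\to z_d^\Delta(X),$$
where the target is viewed as a spectrum. It is compatible with the sequences of Theorems A and B.

For the spectrum of a field, $\mathrm{cl}$ is an equivalence. This is the theorem of Friedlander and Suslin [FS], building on work of Bloch and Lichtenbaum; see [L3, §6.4] for an independent proof. By reduction to fields, $\mathrm{cl}$ is an equivalence for every $X$.

If $d\ge\delta(X)$, every closed subset of $X\times\Delta^n$ is admissible. Then $G_{(d)}(X)\simeq G(X)$, by homotopy invariance of $G$-theory [Q, §7]. If $d+n<\min\delta$, only the empty subset of $X\times\Delta^n$ is admissible. Since $G$-theory with supports is connective, $\pi_kG_{(d)}(X)=0$ for $k<\min\delta-d$. The spectral sequence of the tower therefore converges strongly to $G_*(X)$, with a finite filtration in each degree.

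**(5)** Take $\delta(x)=-\dim\mathcal O_{X,x}$. Here $G=K$ on smooth $X$-schemes. The Adams operation $\psi^2$ acts on the presheaf of spectra $K_{\mathbb Q}$ [R, §5], and hence on the rationalized tower.

At a point of codimension $q$, the group $K_0$ of the local ring with supports in that point is generated by a Koszul complex. This is a pull-back of the Thom class in $K_0^{\{0\}}(\mathbb A^q)$, on which $\psi^2$ acts by $2^q$. Thus $\mathrm{cl}\circ\psi^2=2^q\,\mathrm{cl}$ on the layer $d=-q$.

The differentials commute with $\psi^2$ and join layers with different eigenvalues, so they vanish rationally. The eigenspaces of $\psi^2$ then split the finite filtration of $K_n(X)_{\mathbb Q}$. The $2^q$-eigenspace is $\mathrm{CH}^q(X,n)_{\mathbb Q}$. ∎
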